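\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\wG}{\widetilde{G}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
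\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[On the inverse Galois problem for $E$-functions]{On the inverse Galois problem for $E$-functions and rigid connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the connected linear algebraic groups which are differential Galois groups of Siegel $E$-functions.
Every connected reductive group occurs, and in general the answer is an explicit bound on the generators of the unipotent radical.
For the proof, we construct a rigid connection for each simple group, and we show by a $p$-adic gluing argument that its solutions are given by $E$-functions.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Qb\subset\C$ be the field of algebraic numbers. A power series
$$f(x)=\sum_{n=0}^{\infty}\frac{a_n}{n!}x^n\in\Qb[[x]]$$
is an {\it $E$-function} if it satisfies a non-zero linear differential equation over $\Qb(x)$ and if, for some $C>0$, all conjugates of $a_n$ and a common denominator of $a_0,\ldots,a_n$ are bounded by $C^{n+1}$.
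Let $\cE$ be the ring of $E$-functions, and let $\cN$ be the ring generated by $\cE$, $\log x$ and $x^a$ ($a\in\Q$).
We call a differential module over $\Qb(x)$ an {\it $E$-module} if it has a fundamental matrix with entries in $\Qb(x)\cN$.
By a theorem of Andr\'e \cite{An}, the minimal homogeneous equation of an $E$-function $f\ne0$ defines an $E$-module. We refer to its differential Galois group as the {\it Galois group of $f$}.
By the theorem of Siegel and Shidlovskii and its refinement by Beukers \cite{Be}, this group controls the algebraic relations among the values of $f,f',f'',\ldots$ at algebraic points.

The inverse problem asks which groups arise in this way.
Without the arithmetic conditions, every linear algebraic group is a differential Galois group over $\Qb(x)$ (Mitschi--Singer \cite{MS} in the connected case, Hartmann \cite{Ha} in general). Ramis determines the groups which occur over $\C(x)$ with a prescribed set of singular points (see \cite[Chapter 11]{PS}).
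For $E$-functions, the groups have been computed in particular families.
Beukers--Brownawell--Heckman \cite{BBH} and Katz \cite{Ka} treat the confluent hypergeometric equations, for which the simple factors are classical or of type $G_2$. Fres\'an--Jossen \cite{FJ} use these computations to find an $E$-function which is not a polynomial in hypergeometric ones.
Other exceptional groups appear for the rigid connection of Frenkel--Gross \cite{FG}, which has a Frobenius structure by Xu--Zhu \cite{XZ}; see Xu--Yi \cite{XY} for further rigid connections.
As far as we know, no characterization of the groups which occur has been given.

In this paper, we solve the inverse problem for connected groups.
Let $G$ be a connected linear algebraic group over $\Qb$ with unipotent radical $U$. Put $P=G/U$, and let $T$ be a maximal torus of $P$.
For an irreducible representation $V$ of $P$, let $m_G(V)$ be its multiplicity in $U^{\rm ab}=U/[U,U]$.

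\begin{thm}\label{main:1}
The group $G$ is the Galois group of an $E$-module if and only if
\begin{align}\label{cond}
m_G(V)\le \dim V-\dim V^T+\dim V^P
\end{align}
for every irreducible representation $V$ of $P$.
\end{thm}

For example, all connected reductive groups and all their parabolic subgroups occur. The group $(\Ga^n)^m\rtimes \mathrm{SL}_n$ occurs exactly for $m\le n$, and $(\Lie E_8)^m\rtimes E_8$ occurs exactly for $m\le 240$.
For comparison, Ramis's criterion for arbitrary equations on $\Gm$ with a regular singularity at $0$ is \eqref{cond} for the trivial representation alone.

Our second theorem gives the answer for a single function.

\begin{thm}\label{main:2}
The group $G$ is the Galois group of an $E$-function if and only if it satisfies \eqref{cond} for every $V$ and is not isomorphic to $\Gm^r\times\Ga$ for any $r\ge0$.
\end{thm}

We do not obtain a classification of the disconnected groups.

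The necessity of \eqref{cond} follows from Andr\'e's theorem and an index formula.
At $x=\infty$, the formal solutions of an $E$-module involve exponentials $e^{\beta x}$ with $\beta\in\Qb$. We call these numbers $\beta$ the {\it rates} of the module.
To attain the bound \eqref{cond} for all $V$, one needs an $E$-module with group $P$ whose rates span a $\Q$-vector space of dimension $\dim T$.
The Frenkel--Gross connection does not suffice, since for it this dimension is $\varphi(h)$, where $h$ is the Coxeter number.
The main work is therefore the following theorem.

\begin{thm}\label{main:3}
Let $G$ be a simply connected simple group of rank $r$, and let $\beta_1,\ldots,\beta_r$ be positive algebraic numbers, linearly independent over $\Q$.
There is an $E$-module with Galois group $G$ such that:
\begin{enumerate}
\item its rates span $\Q\beta_1+\cdots+\Q\beta_r$;
\item its monodromy at $x=0$ has a non-trivial unipotent part, and the semisimple part is either trivial or a non-central element of order two.
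\end{enumerate}
\end{thm}

We outline the proof of Theorem \ref{main:3}.
We define a complex connection in the variable $t=x^2$ by prescribing a single Stokes multiplier $u\in G$ (see Lemma \ref{exist_u}).
It is rigid: only finitely many connections have local data of the same kind (see Proposition \ref{rigid}).
For a large prime $p$, we pull it back by a lift of Frobenius on a disc around $0$, and we glue the result to an elementary connection around $\infty$ by Dwork's exponential.
This operation preserves the kind of the local data, and it replaces a normalized radius of convergence by its $p$th root (see Lemma \ref{glue}).
By finiteness the radius equals $1$, and this yields the bound for the denominators.
The idea of combining Frobenius pull-back with the finiteness of rigid objects is due to Esnault--Groechenig \cite{EG} in the case of projective varieties; see also Crew \cite{Cr}.
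A characterization of $E$-operators by $p$-adic radii is given by Manjra--Remmal \cite{MR}.

The contents of the sections are as follows.
Section \ref{sec:E} collects basic properties of $E$-modules, and Section \ref{sec:p} recalls three $p$-adic estimates.
In Section \ref{sec:def}, we define the rigid connection.
Theorems \ref{main:3}, \ref{main:1} and \ref{main:2} are proved in Sections \ref{sec:3}, \ref{sec:1} and \ref{sec:2}, respectively.

\section{$E$-modules and their Galois groups}\label{sec:E}
\subsection{Theorems of Andr\'e and Beukers}
Put $R=\Qb[x,x^{-1}]$. By a connection on $\Gm$ we mean a free $R$-module of finite rank with a connection.
These form a full subcategory of the differential modules over $\Qb(x)$, stable under subquotients.

\begin{thm}[{\cite[Th\'eor\`emes 4.2, 4.3]{An}}, {\cite[Proposition 4.1]{Be}}]\label{AB}
Let $f$ be an $E$-function.
\begin{enumerate}
\item The function $f$ satisfies a non-zero homogeneous equation over $\Qb(x)$ which has a basis of solutions in $\cN$, and whose module over $\Qb((1/x))$ has the form
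\begin{align}\label{formal}
\bigoplus_{\beta\in\Qb}e^{\beta x}\otimes M_\beta\qquad(M_\beta\ \text{regular singular}).
\end{align}
\item If $f(\alpha)=0$ with $\alpha\in\Qb^\times$, then $f(x)/(x-\alpha)$ is an $E$-function.
\end{enumerate}
\end{thm}

\begin{prop}\label{basic}
\begin{enumerate}
\item Every $E$-module has the form \eqref{formal} over $\Qb((1/x))$.
\item Every $E$-module comes from a connection on $\Gm$ which is regular singular at $0$ with rational exponents. In any $R$-basis, it has a fundamental matrix in $\mathrm{GL}_n(\cN)$.
\item Sums, tensor products, duals and subquotients of $E$-modules are $E$-modules.
\item A connection on $\Gm$ which is an extension of $E$-modules is an $E$-module.
\end{enumerate}
\end{prop}

\begin{proof}
The dual of an $E$-module embeds in a sum of modules generated by elements of $\cN$. The class of modules \eqref{formal} is stable under the operations in (3), so (1) follows from Theorem \ref{AB} (1).

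The solutions of an $E$-module are meromorphic on the universal cover of $\C^\times$. Hence its singularities on $\Gm$ are apparent, and it can be written as $y'=Ay$ with $A\in M_n(R)$.
It has a fundamental matrix $Y(x)x^{\Gamma}$, where $\Gamma$ has rational eigenvalues and $Y$ has entries in $\Qb(x)\cE$.
As $Y$ is holomorphic on $\C^\times$, its entries lie in $\cE[x^{-1}]$ by Theorem \ref{AB} (2).
By (1) and the regularity at $0$, we have $\operatorname{tr}A=\beta+a/x$ with $a\in\Q$. The determinant of the fundamental matrix is thus a multiple of $x^ae^{\beta x}$, which is a unit of $\cN$.
This proves (2) and the case of duals in (3). The other cases of (3) are immediate.

Termwise integration shows that every element of $\cN$ has a primitive in $\cN$. Thus (4) follows from (2) by variation of constants.
\end{proof}

\subsection{Local subgroups and de Rham cohomology}
Let $G$ be the Galois group of an $E$-module. Each representation $W$ of $G$ gives an $E$-module $M_W$, which we regard as a connection on $\Gm$.
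We use two subgroups of $G$, defined up to conjugacy (see \cite[Chapter 3]{PS}).

The {\it local group} $H$ is the Galois group over $\Qb((x))$. Over $\C$, it is the Zariski closure of the group generated by the monodromy at $0$. It is the product of a finite cyclic group and $H^0$, and $H^0$ is trivial or isomorphic to $\Ga$.

The {\it exponential torus} $S$ has as its character group the $\Z$-module spanned by the rates, and it acts on the summand of \eqref{formal} indexed by $\beta$ through the character $\beta$.
The irregularity of $M_W$ at $\infty$ is therefore $\dim W-\dim W^S$.
Deligne's index formula (see \cite[Section 2.9]{Ka}) says that $\dim H^1_{\rm dR}-\dim H^0_{\rm dR}$ on $\Gm$ is the sum of the irregularities at $0$ and $\infty$. Hence
\begin{align}\label{index}
\dim H^1_{\rm dR}(\Gm,M_W)=\dim W-\dim W^S+\dim W^G.
\end{align}

\section{Some $p$-adic estimates}\label{sec:p}
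We normalize the absolute value of $\C_p$ by $|p|=p^{-1}$, and we fix $\pi\in\C_p$ with $\pi^{p-1}=-p$.
The first estimate is a form of a theorem of Clark \cite{Cl}.

\begin{lem}\label{Clark}
Let $g\in\Qb[[z]]$ satisfy a non-zero linear differential equation over $\Qb(z)$.
For every embedding $\Qb\to\C_p$, the radius of convergence of $g$ is positive. For all large $p$, it is greater than $p^{-1}$ for every embedding.
\end{lem}

\begin{proof}
The coefficients of $g$ satisfy a recurrence $Q_0(n)c_n=\sum_{j=1}^JQ_j(n)c_{n-j}$ for $n\ge n_0$. Here $Q_j\in\Qb[n]$, and $Q_0$ is monic of some degree $d$ with no integer root $\ge n_0$.
Hence $|c_n|\le C^{n+1}\prod_{k=n_0}^n|Q_0(k)|^{-1}$, and we can take $C=1$ for large $p$.
For a root $a$ of $Q_0$, let $k_0\in[n_0,n]$ be an integer maximizing $\ord_p(k_0-a)$.
Then $\ord_p(k-a)\le\ord_p(k-k_0)$ for the other $k$, and $\ord_p(k_0-a)=O(\log n)$ by the product formula. Therefore
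$$\sum_{k=n_0}^n\ord_p(k-a)\le\frac{n}{p-1}+O(\log n).$$
It follows that the radius is at least $C^{-1}p^{-d/(p-1)}$.
\end{proof}

\begin{lem}\label{Dwork}
Let $p\ge5$. Let $a,b\in\C_p$ satisfy $|b|\le1$ and $|a-b^p|\le p^{-1}$. Then $\exp(bx+ax^p/p)$ is an invertible analytic function on the disc $|x|\le p^{-1/(2p)}$.
\end{lem}

\begin{proof}
Dwork's series $\exp(x+x^p/p)$ converges for $|x|<p^{-(2p-1)/(p^2(p-1))}$ (see \cite[Section VII.2]{Ro}). This radius exceeds $p^{-1/(2p)}$ because $p^2-5p+2>0$.
The remaining factor $\exp((a-b^p)x^p/p)$ converges since $|x|^p\le p^{-1/2}<|\pi|$.
The inverse is obtained by replacing $x$ with $-x$.
\end{proof}

The last estimate is a weak form of the effective bound of Christol and Dwork.

\begin{thm}[{\cite{CD}}, cf. {\cite[Chapter 18]{Ke}}]\label{CD}
For each $n$ there is a constant $b$, independent of $p$, with the following property.
Let $A\in M_n(\mathcal{O}_{\C_p}[z])$ with $A(0)$ nilpotent. Let $Y=\sum_{m\ge0}Y_mz^m$ be the solution of $zY'=AY-YA(0)$ with $Y_0=1$.
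If $Y$ and $Y^{-1}$ converge for $|z|<1$, then $|Y_m|\le(pm)^b$ for all $m\ge1$.
\end{thm}

\section{Definition of the connection $\cM_X$}\label{sec:def}
In this section and the next, $G$ and $\beta_1,\ldots,\beta_r$ are as in Theorem \ref{main:3}.
We regard $G$ as a Chevalley group with maximal torus $T$, Borel subgroup $B=TU_+$ and simple roots $\alpha_1,\ldots,\alpha_r$.
Let $\g\supset\mathfrak{b}\supset\mathfrak{t}$ be the Lie algebras of $G\supset B\supset T$, and let $e_i,h_i,f_i$ be the Chevalley generators. Let $\nu$ be the number of positive roots.
The Chevalley involution $\theta$ of $G$ is given by
$$\theta(e_i)=-f_i,\qquad\theta(f_i)=-e_i,\qquad\theta(h_i)=-h_i.$$
Put $\wG=G\rtimes\langle\theta\rangle$.

\subsection{The Stokes multiplier}
Put $x_i(c)=\exp(ce_i)$, and define nilpotent elements of $\g$ by
$$\xi_i=\Ad(x_i(1))f_i=f_i+h_i-e_i,\qquad \eta_i=\Ad(x_i(-1))f_i=f_i-h_i-e_i.$$
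Note that $\eta_i=\theta(\xi_i)$.

\begin{lem}\label{exist_u}
There is $u\in U_+(\Q)$ such that $\Ad(u)\xi_i=\eta_i$ for all $i$. The coefficient of each $e_i$ in $\log u$ is $-2$.
\end{lem}

\begin{proof}
If $r=1$, we take $u=x_1(-2)$. Suppose that $r\ge2$.
For $i\ne j$, put $n_{ij}=1-\alpha_j(h_i)$. We claim that
\begin{align}\label{Serre}
(\ad\xi_i)^{n_{ij}}\xi_j=\kappa_{ij}\xi_i
\end{align}
for some $\kappa_{ij}\in\Q$.
If $n_{ij}=1$, then $\xi_i$ and $\xi_j$ commute.
Let $n_{ij}\ge2$, and let $\mathfrak{l}_i$ be the span of $e_i,h_i,f_i$.
Each of $e_j$ and $f_j$ generates an $\mathfrak{l}_i$-module of dimension $n_{ij}$, so it is killed by $(\ad\xi_i)^{n_{ij}}$.
The element $h_j$ is the sum of a multiple of $h_i$ and an element commuting with $\mathfrak{l}_i$, and $(\ad\xi_i)^2\mathfrak{l}_i$ is spanned by $\xi_i$.
This proves \eqref{Serre}. Applying $\theta$, we see that the $\eta_i$ satisfy the same relations with the same constants.

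Let $\g=\bigoplus\g_k$ be the grading by height.
We construct $u_k\in U_+(\Q)$ for $k\ge1$ such that
$$\eta_i-\Ad(u_k)\xi_i\in\g_{\ge k-1}\qquad(1\le i\le r),$$
starting from $u_1=1$.
Given $u_k$, let $\delta_i\in\g_{k-1}$ be the component of degree $k-1$ of this difference.
Subtract the relations \eqref{Serre} for $(\eta_i)$ and for $(\Ad(u_k)\xi_i)$, and take the component of degree $k-1-n_{ij}$.
The right-hand sides do not contribute, so $(\delta_i)$ satisfies the linearization of the Serre relations at $(f_i)$.
Hence $f_i\mapsto\delta_i$ extends to a $1$-cocycle of degree $k$ on $\g_{<0}$ with values in $\g$.

By Kostant's theorem \cite{Ko}, the weights of $H^1(\g_{<0},\g)$ are $\alpha_i-s_i(\widetilde\alpha)$, where $\widetilde\alpha$ is the highest root and $s_i$ is the $i$th simple reflection.
Since $r\ge2$, the root $s_i(\widetilde\alpha)$ is positive, so these weights have height $\le0$.
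Therefore $\delta_i=[y,f_i]$ for some $y\in\g_k$, and we put $u_{k+1}=\exp(y)u_k$.
For large $k$, the element $u=u_k$ has the required property.
The last assertion follows by comparing the components of degree $0$ in $\Ad(u)\xi_i=\eta_i$.
\end{proof}

Put $\gamma=(\theta u)^2=\theta(u)u\in G$. For $g\in\wG$, we write $\g^{g}$ for the subalgebra fixed by $\Ad(g)$.

\begin{lem}\label{gamma}
\begin{enumerate}
\item For every $v\in U_+$, we have $\g^{\theta v}\cap\mathfrak{b}=0$.
\item The algebra $\g^{\theta u}$ is generated by $\xi_1,\ldots,\xi_r$ and has dimension $\nu$.
\item The element $\gamma^2$ is unipotent.
\item If $G$ is not of type $A$, then $\gamma$ is not semisimple.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $y\in\mathfrak{b}$ and $\Ad(v)y=\theta(y)$, then $y\in\mathfrak{b}\cap\theta(\mathfrak{b})=\mathfrak{t}$. Comparing the components in $\mathfrak{t}$, we get $y=-y$.

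(2) The $\xi_i$ lie in $\mathfrak{s}:=\g^{\theta u}$. An iterated bracket of the $\xi_i$ equals the same bracket of the $f_i$ plus terms of greater height. Hence the subalgebra which they generate maps onto $\g/\mathfrak{b}$. Now (2) follows from (1).

(3) We first show that no non-trivial subtorus of $G$ has its Lie algebra in the center of $\mathfrak{s}$.
Let $y$ be the derivative of a cocharacter of such a torus.
For the Killing form, $y$ is orthogonal to $[\mathfrak{s},\mathfrak{s}]$. It is also orthogonal to each $\xi_i$, because $\xi_i$ is nilpotent and commutes with $y$.
By (2), $y$ is orthogonal to itself. Since $\ad y$ is semisimple with integer eigenvalues, $y=0$.
We apply this to the identity component of the closure of the group generated by the semisimple part of $\gamma$. It follows that the eigenvalues of $\gamma$ in any representation are roots of unity.

Let $V$ be an irreducible representation with highest weight vector $v_0$, and write $z^{(n)}=z^n/n!$.
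The vectors $f_{i_1}^{(n_1)}\cdots f_{i_s}^{(n_s)}v_0$ span the minimal admissible lattice $V_\Z$ containing $v_0$.
The operator $\xi_i^{(n)}=x_i(1)f_i^{(n)}x_i(-1)$ preserves $V_\Z$, and $\xi_i^{(n)}-f_i^{(n)}$ lowers heights by less than $n$.
By induction on $n_1+\cdots+n_s$, the vectors $\xi_{i_1}^{(n_1)}\cdots\xi_{i_s}^{(n_s)}v_0$ also span $V_\Z$.
Since $uv_0=v_0$ and $x_i(1)\equiv x_i(-1)\pmod2$, we have
$$u\,\xi_{i_1}^{(n_1)}\cdots\xi_{i_s}^{(n_s)}v_0=\eta_{i_1}^{(n_1)}\cdots\eta_{i_s}^{(n_s)}v_0\equiv\xi_{i_1}^{(n_1)}\cdots\xi_{i_s}^{(n_s)}v_0\pmod{2V_\Z}.$$
As $V$ is arbitrary, $u$ lies in the kernel of $G(\Z)\to G(\Z/2\Z)$. This kernel is stable under $\theta$, so it contains $\gamma$.
Thus $(\zeta-1)/2$ is an algebraic integer for every eigenvalue $\zeta$ of $\gamma$. For a root of unity, this forces $\zeta=\pm1$.

(4) Suppose that $\gamma$ is semisimple, so that $\gamma^2=1$.
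Since $u\ne1$, the element $\gamma=\theta(u)u$ of the big cell is not in $T$. Hence $\Ad(\theta u)$ has order four.
Its fixed algebra $\mathfrak{s}$ is reductive, and it is semisimple by the first part of the proof of (3).
By Kac's classification \cite[Section 8.6]{Kac}, such an automorphism corresponds to a node with label $4$ of an untwisted affine diagram, or to a node with label $2$ of a diagram twisted of order two.
Outside type $A$, the possibilities are as follows.
$$\begin{array}{c|cccc}
G&F_4&E_6&E_7&E_8\\ \hline
\dim\mathfrak{s}&18&18,\ 24&33&60,\ 66\\
\nu&24&36&63&120
\end{array}$$
Each of them contradicts (2).
\end{proof}

\begin{lem}\label{finite}
Only finitely many $v\in U_+(\C)$ have the properties that $(\theta v)^4$ is unipotent and $\dim\g^{\theta v}\ge\nu$.
\end{lem}

\begin{proof}
The elements of $\wG$ with unipotent fourth power form finitely many $G$-conjugacy classes. We may therefore fix the class $O$ of $\theta v$.
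We have $\dim O\le\dim G-\nu=\dim B$, while the $B$-orbit of $\theta v$ has dimension $\dim B$ by Lemma \ref{gamma} (1). This orbit is thus open in the irreducible variety $O$.
Consequently, if $v'\in U_+$ and $\theta v'\in O$, then $v'=\theta(b)vb^{-1}$ for some $b\in B$.
This equation gives $\theta(b)\in B$, hence $b\in T$, and then $b^2=1$. There are finitely many such $b$.
\end{proof}

\subsection{Definition of $\cM_X$}
Let $k\supset\Qb$ be an algebraically closed field, and put $t=x^2$.
Let $\mathcal{C}_k$ be the category of connections over $k[t,t^{-1}]$ which are regular singular at $t=0$.
For $Z\in\mathfrak{t}(k)$ and $W\in\Rep_k(\wG)$, put
$$\cL_Z(W)=\{w(x)\in W\otimes k[x,x^{-1}]\mid\theta w(-x)=w(x)\},\qquad\nabla=d-Z\,dx.$$
Since $\theta(Z)=-Z$, this defines a tensor functor $\cL_Z\colon\Rep_k(\wG)\to\mathcal{C}_k$.

\begin{dfn}\label{adm}
An exact $k$-linear tensor functor $\cM\colon\Rep_k(\wG)\to\mathcal{C}_k$ is {\it admissible of type $Z$} if:
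\begin{enumerate}
\item there is an isomorphism of tensor functors $\phi\colon\cM\otimes k((1/t))\to\cL_Z\otimes k((1/t))$;
\item the exponents at $0$ of every $\cM(W)$ lie in $\frac14\Z$;
\item $\cM(\g)$ has at least $\nu$ independent horizontal sections over $k((t))$.
\end{enumerate}
\end{dfn}

These conditions are algebraic, so they can be transported along isomorphisms of fields.
Let $X\in\mathfrak{t}(\Qb)$ be defined by $\alpha_i(X)=\beta_i$.

\begin{prop}\label{rigid}
Over $\C$, there are only finitely many isomorphism classes of admissible functors of type $X$.
One of them, denoted by $\cM_X$, has Galois group $\wG$. Its pull-back to the $x$-line has Galois group $G$ and monodromy $\gamma^{\pm1}$ at $x=0$, up to conjugacy.
\end{prop}

\begin{proof}
By Birkhoff's theorem, restriction to a neighborhood of $\infty$ is a tensor equivalence from $\mathcal{C}_\C$ to the category of differential modules over $\C(\{1/t\})$.
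The latter is tensor equivalent to the category of Stokes data \cite[Theorem 9.11]{PS}.
A Stokes datum is a vector space graded by exponential factors, with a formal monodromy and a triangular unipotent Stokes map for each singular direction. The Stokes maps over one turn can be chosen freely.

The solutions of $\cL_X(W)$ are $e^{Xx}w$ with $w\in W$. Its formal datum is thus $W$, graded by the eigenvalues of $X$, with formal monodromy $\theta$.
These eigenvalues are real, so the positive real axis is the only singular direction on the $t$-line.
With a suitable choice of the sign of $x$ along this axis, the condition on the Stokes map $v_W$ is that $v_W-1$ strictly increases the eigenvalues of $X$.
For a functor $\cM$ with an isomorphism $\phi$ as in Definition \ref{adm} (1), the maps $v_W$ are functorial and compatible with tensor products. They come from an element $v\in\wG(\C)$.
As $X$ is dominant and regular, the condition says that $v\in U_+$.
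Conversely, every $v\in U_+(\C)$ defines such a functor, and determines it up to isomorphism.

The topological monodromy is conjugate to $(\theta v)^{\pm1}$ (see \cite[Section 8.3]{PS}).
Hence conditions (2) and (3) of Definition \ref{adm} are those of Lemma \ref{finite}, which gives the finiteness.
By Lemma \ref{gamma}, they hold for $v=u$. We let $\cM_X$ be the corresponding functor.

The Galois group of $\cM_X$ contains $\theta$, $u$ and the exponential torus. This torus is $T$ because the $\beta_i$ are linearly independent over $\Q$.
The Lie algebra of the Galois group is stable under $T$ and $\theta$, and it contains $\log u$. By Lemma \ref{exist_u}, it contains all $e_i$ and $f_i$. Hence the group is $\wG$.
The non-trivial character of $\wG/G$ corresponds to $t^{1/2}$, which gives the last assertion.
\end{proof}

\begin{rmk}
Rigid $G$-local systems and $G$-connections of slope $1/2$ are among those studied by Yun \cite{Yu} and Jakob--Yun \cite{JY}, and by Jakob \cite{Ja} for $G_2$.
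Stokes multipliers with values in $G$ are developed by Boalch \cite{Bo}, and Hohl--Jakob \cite{HJ} use them to prove rigidity.
Conjugacy classes of dimension $\dim B$ meeting the big Bruhat cell occur in \cite{CCC,Lu}.
In the simply laced case, \eqref{Serre} is the relation for extremal elements considered in \cite{DP}.
\end{rmk}

\section{Proof of Theorem \ref{main:3}}\label{sec:3}
\subsection{Preliminary lemmas}
Fix a faithful self-dual representation $W_0$ of $\wG$ over $\Qb$, and put $M_0=\cM_X(W_0)$.

\begin{lem}\label{descent}
The connection $M_0$ is defined over $\Qb[t,t^{-1}]$.
\end{lem}

\begin{proof}
The connection matrix has coefficients in a finitely generated $\Qb$-subalgebra of $\C$. Thus $M_0$ is the fiber at a $\Qb$-generic point of a family $(M_s)$ over an irreducible variety $\Sigma$ defined over $\Qb$.
The fibers at the $\Qb$-generic points of $\Sigma(\C)$ are the conjugates of $M_0$ under $\operatorname{Aut}(\C/\Qb)$.
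Conjugates of $\cM_X$ are admissible of type $X$, so these fibers fall into finitely many isomorphism classes by Proposition \ref{rigid}.

For each of these classes, the set of $s$ such that $M_s$ belongs to it is a countable union of constructible sets. This is seen by bounding the degrees of a gauge transformation and of its inverse.
These constructible sets and the countably many proper closed subsets defined over $\Qb$ cover $\Sigma(\C)$.
Since $\C$ is uncountable, one of the constructible sets contains a non-empty open set, and hence a point of $\Sigma(\Qb)$.
So a conjugate of $M_0$ is defined over $\Qb$, and then so is $M_0$.
\end{proof}

From now on, we regard $M_0$ as a connection over $\Qb[t,t^{-1}]$.
Given an embedding $\Qb\to\C_p$, we extend it to an isomorphism $\C\simeq\C_p$ and view $\cM_X$ as a functor over $\C_p$.
We say that an admissible functor over $\C_p$ is {\it convergent} if $\phi$ can be chosen so that the entries of every $\phi_W$ and $\phi_W^{-1}$ converge for $p\le|t|<\infty$.

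\begin{lem}\label{conv}
For all large $p$ and all embeddings $\Qb\to\C_p$, the functor $\cM_X$ is convergent.
\end{lem}

\begin{proof}
The maps $\phi_{W_0}^{\pm1}$ are horizontal sections over $\C((1/t))$ of connections defined over $\Qb[t,t^{-1}]$.
They are therefore $\C$-linear combinations of finitely many horizontal sections over $\Qb((1/t))$, and Lemma \ref{Clark} applies to the entries of the latter.
Every $W$ is a direct summand of a sum of tensor powers of $W_0$, and the morphisms of $\mathcal{C}_{\C_p}$ have entries in $\C_p[t,t^{-1}]$. Hence the convergence for $W_0$ implies that for $W$.
\end{proof}

Let $M\in\mathcal{C}_{\C_p}$ have exponents in $\frac14\Z$ at $0$. It has a basis of horizontal sections over $\C_p((t^{1/4}))[\log t]$.
We define $\rho(M)$ to be the largest $\rho\in[0,1]$ such that all series occurring in these sections converge for $0<|t|<\rho|\pi|^2$.
It depends only on the isomorphism class of $M$.

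Let $K$ be a Galois number field with $X\in\mathfrak{t}(K)$.
Let $p\ge5$ be unramified in $K$, and suppose that $\lambda(X)$ is integral at all places above $p$ for every character $\lambda$ of $T$.
Let $\sigma\in\operatorname{Gal}(K/\Q)$ be the Frobenius element determined by the embedding in $\C_p$.

\begin{lem}\label{glue}
Let $Z$ be a Galois conjugate of $X$, and let $\cM$ be a convergent admissible functor of type $Z$ over $\C_p$.
Then there is a convergent admissible functor $\cM'$ of type $Z'=\sigma^{-1}(Z)$ such that
$$\rho(\cM'(W_0))=\rho(\cM(W_0))^{1/p}.$$
\end{lem}

\begin{proof}
Put $F(x)=\pi(x/\pi)^p=-x^p/p$. This map is odd, and it induces $F(t)=t^p/p^2$ on the $t$-line.
Cover the rigid analytic projective line by the discs
$$D_0=\{|t|\le p^{-1/p}\},\qquad D_\infty=\{|t|\ge p^{-1/p}\}.$$
On $D_0\cap D_\infty$ we have $|F(t)|=p$. Since $\cM$ is convergent, $F^*\phi$ is an isomorphism $F^*\cM\to F^*\cL_Z$ on this circle.

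For each character $\lambda$ of $T$, we have $\lambda(Z)\equiv\lambda(Z')^p\pmod p$. By Lemma \ref{Dwork},
$$\varepsilon(x)=\exp(Z'x+Zx^p/p)$$
is an analytic map from the disc $|x|\le p^{-1/(2p)}$ to $T$.
It satisfies $\theta(\varepsilon(-x))=\varepsilon(x)$, and it carries the solutions $\exp(ZF(x))w$ of $F^*\cL_Z(W)$ to the solutions $\exp(Z'x)w$ of $\cL_{Z'}(W)$.
Thus $\varepsilon$ is an isomorphism of tensor functors $F^*\cL_Z\to\cL_{Z'}$ on $D_0\setminus\{0\}$.

For each $W$, choose bases of $F^*\cM(W)$ and $\cL_{Z'}(W)$ over $\C_p[t,t^{-1}]$. They define trivial bundles on $D_0$ and $D_\infty$, respectively, which we glue along the circle by $\varepsilon\circ F^*\phi_W$.
We obtain an analytic vector bundle on $\mathbb{P}^1$ with a connection which is meromorphic at $0$ and $\infty$.
By rigid GAGA it is algebraic. Let $\cM'(W)$ be its restriction to $\Gm$.
Analytic morphisms which are meromorphic at $0$ and $\infty$ are also algebraic. Hence $\cM'(W)$ is independent of the bases, and $\cM'$ is an exact tensor functor.

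By construction, $\cM'$ is isomorphic to $\cL_{Z'}$ over $\mathcal{O}(D_\infty)[t]$. This gives condition (1) of Definition \ref{adm} and the convergence.
It is isomorphic to $F^*\cM$ over $\mathcal{O}(D_0)[t^{-1}]$. Pull-back by $F$ preserves regularity, multiplies exponents by $p$, and sends independent horizontal sections to independent ones. This gives conditions (2) and (3).

Finally, $D_0$ contains the disc $|t|\le|\pi|^2$, so $\rho(\cM'(W_0))=\rho(F^*\cM(W_0))$.
The horizontal sections of $F^*\cM(W_0)$ are obtained by substituting the monomial $F(t)$ for $t$, and
$$|F(t)|/|\pi|^2=(|t|/|\pi|^2)^p.$$
The formula for $\rho$ follows.
\end{proof}

\begin{prop}\label{radius}
For all large $p$ and all embeddings $\Qb\to\C_p$, we have $\rho(M_0)=1$.
\end{prop}

\begin{proof}
Let $d$ be the order of $\sigma$.
By Lemma \ref{conv}, we can apply Lemma \ref{glue} repeatedly to $\cM_X$. After $dj$ steps, we get an admissible functor $\cM_j$ of type $X$ with
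$$\rho(\cM_j(W_0))=\rho(M_0)^{1/p^{dj}}.$$
By Proposition \ref{rigid}, two of the $\cM_j$ are isomorphic. Hence $\rho(M_0)$ is $0$ or $1$, and it is positive by Lemma \ref{Clark}.
\end{proof}

\begin{prop}\label{isE}
The pull-back of $M_0$ to the $x$-line is an $E$-module.
\end{prop}

\begin{proof}
Put $x=z^2$, so that $t=z^4$ and the exponents at $z=0$ are integers.
In a suitable basis over $\Qb[z,z^{-1}]$, the system is $z\,dy/dz=A(z)y$, where $A\in M_n(K'[z])$ for a number field $K'$ and $A(0)$ is nilpotent.
It has a fundamental matrix $Y(z)z^{A(0)}$ with $Y=\sum Y_mz^m$ and $Y_0=1$. Writing $A=\sum A_jz^j$, we have
\begin{align}\label{rec}
(m-\ad A_0)Y_m=\sum_{j\ge1}A_jY_{m-j}.
\end{align}
It suffices to show that the entries of $\sum_kY_{2k}x^k$ and $\sum_kY_{2k+1}x^k$ are $E$-functions. They satisfy linear differential equations, so it remains to bound $\widetilde Y_m:=\lfloor m/2\rfloor!\,Y_m$.

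For any embedding $K'\to\C$, the matrix $Y$ is entire. The slopes of the system at $z=\infty$ are at most $2$, so $Y(z)=O(\exp(C|z|^2))$. Cauchy's inequality gives $|\widetilde Y_m|\le C_1^{m+1}$.

Choose a finite set $\mathcal{S}$ of primes outside which $A$ is integral and Proposition \ref{radius} holds, and consider an embedding $K'\to\C_p$.
If $p\in\mathcal{S}$, then $|\widetilde Y_m|\le C_2^{m+1}$ by Lemma \ref{Clark}.
Let $p\notin\mathcal{S}$. If $p>m$, then $|\widetilde Y_m|\le1$ by \eqref{rec}, since $\ad A_0$ is nilpotent.
In general, $Y(\pi^{1/2}z)$ converges for $|z|<1$ by Proposition \ref{radius}. So does its inverse, because $\det Y$ solves a first order equation without finite singularities and hence has no zero.
Theorem \ref{CD} gives $|Y_m|\le(pm)^b|\pi|^{-m/2}$.
Since $|k!|\le pk|\pi|^k$ for $k\ge1$, we obtain
$$|\widetilde Y_m|\le(pm)^{b+2}\qquad(m\ge1).$$
Therefore $\widetilde Y_0,\ldots,\widetilde Y_m$ have a common denominator which is at most
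$$C_3^{m+1}\prod_{p\le m}p\,(pm)^{b+2}\le C_4^{m+1},$$
where we used that there are $O(m/\log m)$ primes up to $m$.
\end{proof}

\subsection{Proof of Theorem \ref{main:3}}
We distinguish two cases. The construction above applies in all types, but in type $A$ the element $\gamma$ can be semisimple.

\medskip
\noindent\fbox{Case I: $G$ is not of type $A$}
\smallskip

Let $M$ be the pull-back of $M_0$ to the $x$-line. By Propositions \ref{rigid} and \ref{isE}, it is an $E$-module with Galois group $G$.
Its rates are the numbers $\lambda(X)$ for the weights $\lambda$ of $W_0$, so (1) holds.
By Lemma \ref{gamma}, the unipotent part of $\gamma$ is non-trivial and the semisimple part $\gamma_s$ satisfies $\gamma_s^2=1$.
This gives (2), unless $\gamma_s$ is central and non-trivial.

In that case, write $M=M^+\oplus M^-$ according to the eigenvalues of $\gamma_s$, and replace $M$ with $M^+\oplus(x^{1/2}\otimes M^-)$.
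As $G$ is connected, the Galois group of $M\oplus x^{1/2}$ is $G\times\Z/2\Z$. It acts on the new module through $(g,i)\mapsto g\gamma_s^i$.
So the new module has Galois group $G$, the same rates, and non-trivial unipotent monodromy.

\medskip
\noindent\fbox{Case II: $G=\mathrm{SL}_n$}
\smallskip

Here we use the classical Laplace transforms of Jordan--Pochhammer type.
Write $X=\operatorname{diag}(a_1,\ldots,a_n)$, and put $\mu_1=\cdots=\mu_{n-1}=1/n$ and $\mu_n=1/n-1$.
The algebraic function $\psi(s)=\prod_i(1-a_i/s)^{\mu_i}$ is holomorphic at $s=\infty$. Integrating over a large circle, we define
$$y_i(x)=\frac{\mu_i}{2\pi\sqrt{-1}}\oint\frac{e^{xs}\psi(s)}{s-a_i}\,ds,$$
where $\pi$ now has its usual meaning.
These are $E$-functions by Eisenstein's theorem, and $y_i(0)=\mu_i\ne0$. Integration by parts gives
\begin{align}\label{JP}
y_i'=a_iy_i-\frac{\mu_i}{x}(y_1+\cdots+y_n)\qquad(1\le i\le n).
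\end{align}
Since $\sum\mu_i=0$, the residue at $0$ is nilpotent and non-zero. Hence the monodromy is unipotent and non-trivial.

At $\infty$, the system \eqref{JP} is formally the sum of the modules $e^{a_ix}x^{-\mu_i}$.
A submodule corresponds formally to a subset $I$ of the indices. Its determinant has an integer exponent at $0$, so $\sum_{i\in I}\mu_i\in\Z$, and $|I|$ is $0$ or $n$.
Thus \eqref{JP} is irreducible. It is then equivalent to the minimal equation of $y_1$, and so it is an $E$-module.

Its Galois group lies in $\mathrm{SL}_n$, as the trace of \eqref{JP} is zero.
It is connected, because its group of components is generated by the image of the monodromy.
It contains the exponential torus, which is a maximal torus of $\mathrm{SL}_n$.
The only connected irreducible subgroup of $\mathrm{SL}_n$ containing a maximal torus is $\mathrm{SL}_n$ itself. This completes the proof. \qed

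\section{Proof of Theorem \ref{main:1}}\label{sec:1}
Let $G$, $U$, $P$ and $T$ be as in the introduction. We fix a Levi decomposition $G=U\rtimes P$.
For $\ell\in\Hom_P(U^{\rm ab},V)$, the induced homomorphism $G\to V\rtimes P$ defines an extension of representations
\begin{align}\label{ext}
0\to V\to V_\ell\to\Qb\to0.
\end{align}
Its class depends linearly on $\ell$. It does not split if $\ell\ne0$, since $U$ then acts non-trivially on $V_\ell$.

\subsection{Necessity}
Suppose that $G$ is the Galois group of an $E$-module.
The functor $W\mapsto M_W$ to connections on $\Gm$ is exact and fully faithful. Hence \eqref{ext} gives an injection
$$\Hom_P(U^{\rm ab},V)\to H^1_{\rm dR}(\Gm,M_V).$$
The image of the exponential torus $S$ in $P$ lies in a conjugate of $T$, so $\dim V^S\ge\dim V^T$.
Now \eqref{cond} follows from \eqref{index}.

\subsection{Sufficiency}
For an algebraic group $G_1$ and $A\in\Lie(G_1)\otimes R$, we have a tensor functor $W\mapsto(W\otimes R,\,d-A\,dx)$ on $\Rep(G_1)$.
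Using the fiber at $x=1$, we regard its Galois group as a subgroup of $G_1$.
We say that $A$ {\it realizes} $G_1$ if this subgroup is $G_1$ and all the connections obtained are $E$-modules.

\begin{lem}\label{reductive}
There is $A_P\in\Lie(P)\otimes R$ realizing $P$ whose exponential torus is a maximal torus.
If $P$ is not a torus, its monodromy at $0$ can be taken to satisfy Theorem \ref{main:3} (2).
\end{lem}

\begin{proof}
Take a central isogeny $\widetilde P=T_0\times G_1\times\cdots\times G_s\to P$, where $T_0$ is a torus and the $G_j$ are simply connected and simple.
Choose $\dim T$ positive algebraic numbers, linearly independent over $\Q$, and distribute them among the factors according to their ranks.
Let $A_0\in\Lie(T_0)$ have as its coordinates the numbers given to $T_0$.

For $G_j$, take the $E$-module of Theorem \ref{main:3}. Its underlying $G_j$-torsor over $R$ is trivial.
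Indeed, it is trivial over the $C_1$-field $\Qb(x)$ by the theorem of Springer and Steinberg. It then reduces to a Borel subgroup over $R$, because the flag variety is proper. Torsors under a Borel subgroup are trivial since $R$ is a principal ideal domain.
Thus this $E$-module is given by some $A_j\in\Lie(G_j)\otimes R$ realizing $G_j$.

Put $A_P=A_0+\cdots+A_s$, and let $P'\subset\widetilde P$ be its Galois group.
By the choice of the rates, the exponential torus is a maximal torus of $\widetilde P$.
Since $P'$ maps onto $G_j$, the group $P'\cap G_j$ is normal in $G_j$. It contains a maximal torus of $G_j$, so it equals $G_j$.
Hence $P'=\widetilde P$. By Proposition \ref{basic} (3), $A_P$ realizes $\widetilde P$ and $P$.
Property (2) of Theorem \ref{main:3} passes to the product and to its quotient by a finite central subgroup.
\end{proof}

The following step uses Kovacic's reduction to $U^{\rm ab}$ (\cite{Kov}, cf. \cite{MS}).

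\begin{lem}\label{unipotent}
Suppose that $G$ satisfies \eqref{cond} for every $V$. Let $A_P$ realize $P$, with exponential torus a maximal torus.
Then there is $A_U\in\Lie(U)\otimes R$ such that $A_P+A_U$ realizes $G$.
\end{lem}

\begin{proof}
Write $U^{\rm ab}=\bigoplus_VV^{m_G(V)}$, and identify it with its Lie algebra.
By \eqref{cond} and \eqref{index}, we can choose elements $w_{V,j}\in V\otimes R$ $(1\le j\le m_G(V))$ such that the classes of $w_{V,j}\,dx$ in $H^1_{\rm dR}(\Gm,M_V)$ are linearly independent.
Let $A_U$ be a lift of $w=(w_{V,j})\in U^{\rm ab}\otimes R$.
Every representation of $G$ is an iterated extension of representations of $P$. By Proposition \ref{basic} (4), the connections defined by $A_P+A_U$ are $E$-modules.

Let $G'\subset G$ be the Galois group. It maps onto $P$.
Suppose that $G'\ne G$. Then $G'\cap U\ne U$. Since $U$ is nilpotent, the image of $G'\cap U$ in $U^{\rm ab}$ is a proper $P$-submodule.
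It is killed by some non-zero $\ell\in\Hom_P(U^{\rm ab},V)$ with $V$ irreducible.
Then $G'$ acts on $V_\ell$ through the reductive group $G'/(G'\cap U)$, so \eqref{ext} splits over $G'$.
This means that the class of $\ell(w)\,dx$ vanishes. But $\ell(w)$ is a non-trivial linear combination of the $w_{V,j}$, which is a contradiction.
\end{proof}

Lemmas \ref{reductive} and \ref{unipotent} complete the proof of Theorem \ref{main:1}.

\section{Galois groups of $E$-functions}\label{sec:2}
\subsection{A criterion}
\begin{lem}\label{core}
A group $G$ is the Galois group of an $E$-function if and only if it is the Galois group of an $E$-module whose local group $H$ contains no non-trivial closed normal subgroup of $G$.
In the latter case, the $E$-function can be chosen to have stabilizer $H$.
\end{lem}

\begin{proof}
For an $E$-function $f$, the solution space of the minimal equation is spanned by the Galois conjugates of $f$.
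The local group fixes $f$. A normal subgroup contained in it fixes all the conjugates, and so it is trivial.

Conversely, let $H$ be as in the statement.
By Chevalley's theorem, $H$ is the stabilizer of a line in a representation of $G$. All characters of $H$ have finite order. Passing to a tensor power, we find a representation $W$ and a vector $w\in W$ with stabilizer $H$.
We view $w$ as a solution $(y_1,\ldots,y_n)$ of $M_W$, written in an $R$-basis.
By Proposition \ref{basic} (2), we have $y_i\in\cN\cap\Qb((x))=\cE[x^{-1}]$.
Let $f$ be a cyclic vector of the differential module $\sum_i\Qb(x)y_i$. After multiplication by a polynomial, $f$ is an $E$-function.
Its stabilizer is $H$, so its Galois group is $G/\bigcap_{g\in G}gHg^{-1}=G$.
\end{proof}

\subsection{Proof of Theorem \ref{main:2}}
The condition \eqref{cond} is necessary by Theorem \ref{main:1}.
Suppose that $G=\Gm^r\times\Ga$ is the Galois group of an $E$-module.
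The quotient $\Ga$ gives a non-split extension of the trivial connection on $\Gm$ by itself, so $\log x$ lies in the Picard--Vessiot field.
Then $H^0$ is non-trivial, and it must be the normal subgroup $\Ga$. By Lemma \ref{core}, $G$ is not the Galois group of an $E$-function.

Now let $G$ satisfy \eqref{cond} and not be of this form. We verify the criterion of Lemma \ref{core} for a realization given by Lemma \ref{unipotent}.
Let $N\subset H$ be a closed normal subgroup of $G$.

\medskip
\noindent\fbox{Case I: $P$ is not a torus}
\smallskip

Take $A_P$ as in Lemma \ref{reductive}. The image of $H^0$ in $P$ is a non-trivial unipotent group, so it is not normal in $P$.
Hence $N$ is finite, and therefore central in $G$.
The finite part of $H$ injects into $P$, and its image contains no non-trivial central element. Thus $N=1$.

\medskip
\noindent\fbox{Case II: $P$ is a torus and $\dim U\ne1$}
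\smallskip

Take $A_P$ constant, with coordinates linearly independent over $\Q$. Then $H\subset U$.
Suppose that $N\ne1$. Then $N=H\simeq\Ga$ and $U/H\ne1$. So there are a one-dimensional representation $V$ of $P$ and a non-zero $\ell\in\Hom_P(U^{\rm ab},V)$ which kills the image of $H$.
The extension \eqref{ext} gives a non-zero class in $H^1_{\rm dR}(\Gm,M_V)$ which vanishes over $\Qb((x))$.
Here $M_V=(R,d-\beta\,dx)$ for some $\beta\in\Qb$, and the cohomology has dimension one by \eqref{index}.
The functional $\omega\mapsto\operatorname{Res}_{x=0}(e^{-\beta x}\omega)$ on it is injective, as it takes the value $1$ on $dx/x$.
It kills every class which vanishes over $\Qb((x))$, and we reach a contradiction.

\medskip
\noindent\fbox{Case III: $P$ is a torus and $\dim U=1$}
\smallskip

By assumption, $P$ acts on $U$ through a non-trivial character $\chi$.
Choose a cocharacter $\mu$ and a prime $q$ with $q\nmid\langle\chi,\mu\rangle$. Add $\mu/(qx)$ to the constant element $A_P$ of Case II.
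The image of $H$ in $P$ then has order $q$, and it acts non-trivially on $U$.
Since $H$ is commutative, $H\cap U=1$. So $H$ is a non-central subgroup of prime order, and $N=1$. \qed

\begin{cor}
Let $G$ be a connected semisimple group, $G\ne1$. There is an $E$-function $f$ with Galois group $G$ such that
$$\operatorname{trdeg}_{\Q}\Q(f(\alpha),f'(\alpha),f''(\alpha),\ldots)=\dim G-1$$
for every $\alpha\in\Qb^\times$ which is not a singular point of the minimal equation of $f$.
\end{cor}

\begin{proof}
In Case I above, the stabilizer $H$ of $f$ has dimension one. Hence $f$ and its derivatives generate a field of transcendence degree $\dim G-1$ over $\Qb(x)$.
The theorem of Siegel and Shidlovskii (see \cite[Theorem 1.1]{Be}) gives the same transcendence degree for the values.
\end{proof}

\end{document}
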